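\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\newtheorem*{Question}{Question}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\vep}{\varepsilon}
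\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\df}{def}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title[Actions with higher rank affine fibers]{Local classification of smooth actions with higher rank affine fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\rho$ be a higher rank $\ZZ^k$ action by automorphisms of a torus or a compact nilmanifold $X$, and let $\beta$ be an arbitrary smooth $\ZZ^k$ action on a closed manifold $Y$. We prove that every smooth action close to $\rho\times\beta$ is $C^\infty$-conjugate to a skew product over $Y$ which is affine on the fibers, with linear part $\rho$. No intersection property, arithmetic condition, invariant volume or domination is assumed. An example shows that the skew product cannot be replaced by a product. The proof is a KAM scheme with separate frequency scales along $X$ and $Y$.
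\end{abstract}
\maketitle

\section{Introduction}

Let $X=\sG/\Lambda$ be a compact nilmanifold of dimension $d\geq1$, for instance a torus, and let $Y$ be a closed manifold, possibly a point. We call a diffeomorphism of $M=X\times Y$ \emph{skew-affine} if it has the form
\begin{equation}\label{skew}
(x,y)\longmapsto\big(c(y)\cdot A(x),\ b(y)\big).
\end{equation}
Here $A$ is an automorphism of $X$, $b\in\mathrm{Diff}^\infty(Y)$, and $c$ is a smooth map from $Y$ to the group $\sG/(\Lambda\cap Z(\sG))$ of left translations of $X$. A $\ZZ^k$ action $\alpha$ is \emph{skew-affine with linear part} $\rho:\ZZ^k\to\mathrm{Aut}(X)$ if each $\alpha(a)$ has the form \eqref{skew} with $A=\rho(a)$. The maps $b$ then form an action $\beta$ on $Y$, the \emph{factor action}. The basic examples are the products $\rho\times\beta$.

We assume throughout that $\rho$ is \emph{higher rank}: there is no nontrivial invariant quotient torus of $X$ on which $\rho$ acts through a finite or virtually cyclic group. We want to describe the smooth actions near $\alpha$. The following cases have been studied.

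$\bullet$ If $Y$ is a point, local rigidity is due to Damjanovi\'c and Katok \cite{DK} on tori. The extension to nilmanifolds is the subject of the preprint \cite{SY} of Spatzier and Yang.

$\bullet$ If $X$ and $Y$ are tori and $\beta$ acts by simultaneously Diophantine translations, Damjanovi\'c and Fayad \cite{DF} linearize the perturbations that have the same translation vectors along $Y$.

$\bullet$ Chen and Damjanovi\'c \cite{CD} consider $\ZZ^2$ actions by maps $(x,y)\mapsto(Ax,y+\tau(x))$ of $\TT^d\times\TT^s$. These are smoothly conjugate to products with translations \cite[Proposition 3.1]{CD}. After this reduction, their main result reads as follows.

\begin{The}[{\cite[Theorem A]{CD}}]\label{thmCD}
Let $\rho$ be a higher rank $\ZZ^2$ action on $\TT^d$ and let $\beta$ act on $\TT^s$ by rational translations. A smooth action sufficiently close to $\rho\times\beta$ is $C^\infty$-conjugate to it, provided that two independent elements from a prescribed finite subset of $\ZZ^2$ have the intersection property.
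\end{The}

In \cite{DF} and \cite{CD} the factor action is isometric, and a hypothesis on the perturbation keeps it from changing. This leaves the following problem.

\begin{Question}
What does an arbitrary perturbation of $\rho\times\beta$ look like? What happens if $\beta$ is not isometric, or if $X$ is not a torus?
\end{Question}

We answer it for every $\beta$ and every $X$.

\subsection{Background}
Higher rank Anosov actions on nilmanifolds are locally rigid \cite{KS} and globally rigid \cite{FKS,RW}. For extensions of such actions there are geometric methods based on invariant foliations; see \cite{DX,DWX,San}. Damjanovi\'c and Zhang \cite{DZ} recently proved that a rank-one factor of an Anosov action persists under $C^1$-small perturbations if some element is trivial on the factor and Anosov on the fibers. They also mention forthcoming work on the smoothness of conjugacies transverse to a factor, under strong mixing assumptions. In our setting $\rho$ need not contain an Anosov element, and $\beta$ may expand and contract faster than $\rho$. So we have no normally hyperbolic foliation to start from.

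\subsection{The main results}
Distances between actions are measured on the standard generators of $\ZZ^k$.

\begin{Main}\label{A}
Let $\alpha$ be a skew-affine $\ZZ^k$ action on $X\times Y$ whose linear part $\rho$ is higher rank. There is an integer $\mu=\mu(\alpha)$ such that, for every $C^\infty$ action $\widetilde\alpha$ sufficiently $C^\mu$-close to $\alpha$, there is $U\in\mathrm{Diff}^\infty(X\times Y)$ for which $U^{-1}\circ\widetilde\alpha\circ U$ is skew-affine with linear part $\rho$. Moreover, $U$ tends to the identity in $C^3$ as $\widetilde\alpha$ tends to $\alpha$ in $C^\mu$.
\end{Main}

Thus the fibration by copies of $X$ persists smoothly, together with the affine structure of its fibers. Only the factor action and the translation part $c$ can change. Besides all products, Theorem \ref{A} covers every affine action on a torus whose linear part is higher rank on an invariant subtorus $X$.

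One might expect every perturbation of $\rho\times id$ to be smoothly conjugate to a product. This is false, even for Cartan actions on $\TT^3$.

\begin{Main}\label{B}
Let $\rho$ be a higher rank action on $\TT^d$ by diagonalizable matrices with positive eigenvalues. Then $\rho\times id_{\TT^1}$ is a $C^\infty$ limit of smooth actions which are not $C^\infty$-conjugate to any product $\rho\times\beta'$.
\end{Main}

Rigidity statements now follow from properties of the new factor action. Fix $\delta>0$. Following \cite{CD}, we say that $F:M\to M$ has the \emph{intersection property} if $F(\Sigma)\cap\Sigma\ne\emptyset$ for the graph $\Sigma$ of every map $X\to Y$ that is $\delta$-close in $C^1$ to a constant. Let $\fg$ be the Lie algebra of $\sG$.

\begin{Main}\label{C}
Let $\rho$ be higher rank, and let $\beta$ be trivial on the subgroup $\Gamma$ generated by independent elements $n_1,\dots,n_k\in\ZZ^k$. Assume that $\rho(\Gamma)$ fixes no nonzero vector of $\fg$, which is automatic if $X$ is a torus. If a smooth action $\widetilde\alpha$ is sufficiently $C^\mu$-close to $\rho\times\beta$ and each $\widetilde\alpha(n_i)$ has the intersection property, then $\widetilde\alpha$ is $C^\infty$-conjugate to $\rho\times\beta$.
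\end{Main}

This contains Theorem \ref{thmCD}, since an element near a nontrivial translation of $\TT^s$ cannot have the intersection property. For trivial $\beta$ it answers \cite[Problem 1]{CD} for every higher rank action on a nilmanifold with no fixed vector in $\fg$.

\begin{Rem}
If $Y$ is a point, Theorem \ref{A} gives a conjugacy to an affine action, and Theorem \ref{C} gives a conjugacy to $\rho$ when no vector is fixed. This case should be credited to \cite{DK,SY}, although we use neither result. Some condition on fixed vectors is needed. For instance, let $\rho$ act on a Heisenberg nilmanifold, trivially on the center. Composing an ergodic generator with a generic small central rotation destroys its fixed points.
\end{Rem}

\subsubsection{Volume preserving actions}
Theorems B and C of \cite{CD} treat $Y=\TT^1$, assuming rational rotation numbers and an invariant torus. We obtain a classification without either assumption.

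\begin{Main}\label{D}
Let $\rho$ be higher rank and let $\beta$ be any action on $\TT^1$ by rotations. Every smooth action that is sufficiently $C^\mu$-close to $\rho\times\beta$ and preserves a smooth volume is $C^\infty$-conjugate to a skew-affine action over an action $\beta'$ by rotations. If $\rho$ contains an Anosov element, it is $C^\infty$-conjugate to $\rho\times\beta'$.
\end{Main}

\subsection{Strategy of the proof}
We use the KAM method for higher rank actions introduced in \cite{DK}. At each step we remove the part of the error that has zero mean along $X$, and absorb the mean into the reference skew-affine maps. There are two new difficulties.

(I) Solving the linearized equations takes iterates of the reference maps. This causes a loss of derivatives along $Y$ that is proportional to the order of differentiation, with a factor as large as the expansion of $\beta$ dictates. There is no comparable loss along $X$, and only frequencies along $X$ have to be truncated to make the equations solvable in finite time. We therefore measure derivatives on two scales, $R$ along $X$ and $L\geq R$ along $Y$, and let $R$ grow very slowly.

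(II) The equations are twisted by the derivative of $\beta$, whose growth may exceed the mixing rate of $\rho$. So we do not use mixing. A high derivative $W^Nh$ of the solution, along a Lyapunov direction $W$, is given by a rapidly convergent series in a suitable direction of $\ZZ^k$. We recover $h$ from these derivatives by an algebraic identity. Higher rank provides this identity and makes the different series compatible. Choosing the direction of summation according to the derivative is an idea from \cite{DK,FKS,RW,SY}.

\subsection{Further discussion}
As in \cite{DK,DF,CD}, we need closeness in $C^\mu$ for a large $\mu$. We do not know whether $C^1$-closeness suffices. Our solutions of the linearized equations are only approximate, and we do not construct the tame splitting asked for in \cite[Problem 2]{CD}.

\subsection{Organization of the paper}
Section \ref{s2} sets up weights, vector fields and norms. Section \ref{s3} contains two algebraic tools, which Section \ref{s4} applies to the linearized equations. Theorem \ref{A} is proved in Section \ref{s5}, and Theorems \ref{B}--\ref{D} in Section \ref{s6}.

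\subsection{Notation}
The letter $C$ denotes constants that depend only on $\alpha$. Subscripts indicate further dependence. We write $\cE=\{\pm e_1,\dots,\pm e_k\}$ and $Q_T=[-T,T]^k\cap\ZZ^k$. A \emph{path} in $\ZZ^k$ has steps in $\cE$. For a linear form $\chi$ on $\RR^k$, we let $a_\chi$ be a vertex of $Q_T$ where $\chi$ is minimal. Every $a\in Q_T$ is joined to $a_\chi$ by a path in $Q_T$, of length at most $2kT$, along which $\chi$ does not increase.

\section{Preliminaries}\label{s2}

\subsection{Weights and the higher rank condition}
We identify $\fg$ with the right-invariant vector fields on $X$. Its enveloping algebra $\cU(\fg)$ then acts by differential operators. We also write $\rho(a)$ for the induced automorphism of $\fg$. There is an invariant splitting $\fg=\bigoplus\fg^\chi$, indexed by linear forms $\chi$ on $\RR^k$ called the \emph{weights}, with
\begin{equation}\label{weights}
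\|\rho(a)|_{\fg^\chi}\|\leq C(1+|a|)^Ce^{\chi(a)},\qquad[\fg^\chi,\fg^{\chi'}]\subset\fg^{\chi+\chi'}.
\end{equation}
Invariant subquotients of $\fg$ split in the same way. The spaces $\fg^\chi$ are defined over the real algebraic numbers.

Fix a basis $W_i\in\fg^{\chi_i}$, $1\leq i\leq d$, and declare it orthonormal. Put $\Delta=-\sum W_i^2$ and $\|w\|_t=\|(1+\Delta)^{t/2}w\|_{L^2(X)}$. Let $\fg=\fc_1\supset\fc_2\supset\cdots$ be the lower central series and let $\mathsf C_j=\exp\fc_j$. For a line $\ell\subset(\RR^k)^*$ through $0$, let $\fh_\ell$ be the subalgebra generated by the $W_i$ with $\chi_i\notin\ell$.

\begin{Lem}\label{irr}
For every $\ell$ and $j$, no nonzero rational linear form on $\fc_j/\fc_{j+1}$ vanishes on the image of $\fh_\ell\cap\fc_j$.
\end{Lem}
\begin{proof}
By \eqref{weights}, $\fh_\ell$ is normalized by $\fg^\chi$ for $\chi\in\ell$. Hence it is an ideal.

Let $j=1$. The rational forms that vanish on $\fh_\ell$ form an invariant space. If it is nonzero, a minimal invariant subspace defines a quotient torus that is irreducible over $\QQ$ and has all its weights in $\ell$. On this torus $\rho$ acts by units of a number field, and the weights are the coordinates of the logarithmic embedding. That embedding has finite kernel and discrete image. So $\rho$ acts through a finite or virtually cyclic group, a contradiction.

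Let $j>1$ and let $\omega$ be a rational form on $\fc_j/\fc_{j+1}$ that vanishes on $\fh_\ell\cap\fc_j$. The rational subspace $\{W:\omega([W,\fc_{j-1}])=0\}$ contains $\fh_\ell+\fc_2$. By the first case it equals $\fg$, so $\omega=0$.
\end{proof}

\subsection{Vector fields and skew-affine maps}
Fix a Riemannian metric on $Y$. A vector field on $M$ is a map $u=(u_1,u_2)$ with $u(x,y)\in E_y:=\fg\oplus T_yY$. We write $\bar u(y)=\int_Xu(x,y)\,dx$. Operators on functions of $x$ act on $u(\cdot,y)$ componentwise.

If $G$ has the form \eqref{skew}, then $DG(x,y):E_y\to E_{b(y)}$ does not depend on $x$. Its restriction to $\fg$ is $\Phi_G(y)=\Ad(c(y))A$. The pullback $G^*u=(DG)^{-1}u\circ G$ therefore commutes with averaging. On the fiber over $y$ it satisfies
\begin{equation}\label{chain}
p\,G^*u=G^*\big((\Phi_G(y)p)\,u\big),\qquad p\in\cU(\fg).
\end{equation}

Every map close to the identity can be written uniquely as
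\[
\Exp u:(x,y)\longmapsto\big(\exp(u_1(x,y))\,x,\ \exp_y u_2(x,y)\big)
\]
with $u$ small. The maps $\Exp z$, with $z$ small and independent of $x$, are skew-affine. They form a local group that is normalized by skew-affine maps. Suppose that $u$ and $v$ have $C^1$ norm at most $\eta$, and that $G^{\pm1}$ lie in a $C^2$-bounded set. By Taylor's formula, up to errors $O(\eta^2)$ in $C^0$,
\begin{equation}\label{taylor}
\Exp u\circ\Exp v=\Exp(u+v),\qquad\Exp u\circ G=G\circ\Exp(G^*u),
\end{equation}
and $\Exp u$ is the time-one map of $u$.

Let $\cN$ be a small $C^3$ neighborhood of $\alpha$ in the space of smooth actions. For $F\in\cN$ and $e\in\cE$, write $F_e=F(e)$ and define $\phi_e,G_e,f_e,u_e$ by
\[
F_e=\alpha(e)\circ\Exp\phi_e,\quad G_e=\alpha(e)\circ\Exp\bar\phi_e,\quad F_e=G_e\circ\Exp f_e,\quad u_e=f_e-\bar f_e.
\]
The maps $G_e$ are skew-affine, but they need not commute. The \emph{defect} of $F$ is
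\[
\df(F)=\max_{e\in\cE}\|f_e\|_{C^0}.
\]
If each $F_e$ is within $\eta$ in $C^0$ of a map $\alpha(e)\circ\Exp z_e$, with $z_e$ small and independent of $x$, then $\|\phi_e-\bar\phi_e\|_{C^0}\leq C\eta$. Hence $\df(F)\leq C\eta$.

\subsection{Norms with two scales and smoothing operators}
For a map $F$ between complete Riemannian manifolds, let $|F|_r$ be the largest of the numbers $1$ and $\sup|\nabla^jDF|$, $0\leq j<r$. We need the usual tame estimates (compare \cite{Ham}) with constants that do not depend on the metrics.

\begin{Lem}\label{tame}
If $|F|_1,|F'|_1\leq K$, then $|F\circ F'|_r\leq C_{r,K}(|F|_r+|F'|_r)$. If $|F^{\pm1}|_1\leq K$, then $|F^{-1}|_r\leq C_{r,K}|F|_r$. The constants are independent of the metrics.
\end{Lem}
\begin{proof}
Landau's inequality along geodesics gives $\|\nabla\mathsf T\|^2\leq4\|\mathsf T\|\,\|\nabla^2\mathsf T\|$ for any tensor $\mathsf T$ along $F$. Iterating it yields $\|\nabla^jDF\|\leq C_rK|F|_r^{j/(r-1)}$ for $0<j<r$. By the chain rule, $\nabla^jD(F\circ F')$ is a sum of boundedly many products of factors $\nabla^iDF$ and $\nabla^iDF'$, whose orders $i$ add up to $j$. The same holds for $\nabla^jDF^{-1}$, with factors $DF^{-1}$ and $\nabla^iDF$. Both estimates follow.
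\end{proof}

For $1\leq R\leq L$, multiply lengths by $R$ on $X$ and by $L$ on $Y$. The resulting product metrics on $M$ have uniformly bounded geometry, and they all have the same Levi-Civita connection. Write $|F|_{r;R,L}$ for the corresponding norm of a map $F:M\to M$. Comparing lengths gives
\begin{equation}\label{scale}
|F|_{r;1,1}\leq L^r|F|_{r;R,L},\qquad|F|_{r;R',L'}\leq\frac{L'}L|F|_{r;R,L}\quad\text{if }1\leq\frac{R'}R\leq\frac{L'}L.
\end{equation}
Only one block of $DF$ is magnified by the rescaling, namely the $x$-derivative of the $Y$-component, and the factor is $L/R$. This block vanishes for skew-affine maps. So for $F\in\cN$,
\begin{equation}\label{lip}
|G_e^{\pm1}|_{1;R,L}\leq C,\qquad\text{and}\qquad|F_e|_{1;R,L}\leq C\quad\text{if }\|f_e\|_{C^1}\leq1/L.
\end{equation}

Let $S_R$ be the spectral projection of $\Delta$ to $[0,R^2]$. Let $S'_L$ be the spectral projection to $[0,L^2]$ of the connection Laplacian of the bundle $E\to Y$, acting in the variable $y$. These projections commute. For $t'\geq t$ and $n\geq\dim Y$,
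\begin{equation}\label{smooth}
\begin{gathered}
\|S_Rw\|_{t'}\leq C_{t,t'}R^{t'-t}\|w\|_t,\qquad\|(1-S_R)w\|_t\leq R^{t-t'}\|w\|_{t'},\\
\|(1-S'_L)v\|_{C^0(Y)}\leq C_nL^{\dim Y-n}\|v\|_{C^n(Y)}.
\end{gathered}
\end{equation}
By the Sobolev embedding theorem, a vector field with $h=S_RS'_Lh$ satisfies
\begin{equation}\label{band}
\|\nabla_x^i\nabla_y^jh\|_{C^0}\leq C_{i,j}R^iL^{j+\dim M}\|h\|_{C^0}.
\end{equation}

\section{Two algebraic tools}\label{s3}

\subsection{Recovering a function from high derivatives}
The proof of the first lemma is a standard argument on integrable modules; compare \cite[Chapter 3]{Kac}.

\begin{Lem}\label{ideal}
Let $\fh$ be a nilpotent Lie algebra generated by $V_1,\dots,V_l$. For every $N$ there is $N'$ such that every product of at least $N'$ elements of $\fh$ lies in the left ideal $I=\sum_i\cU(\fh)V_i^N$.
\end{Lem}
\begin{proof}
Each $V_i$ acts locally nilpotently on the module $\cU(\fh)/I$, because $\ad V_i$ is locally nilpotent on $\cU(\fh)$ and $V_i^N\in I$. So $e^{tV_i}$ acts on this module. It follows that the set of elements of $\fh$ acting locally nilpotently is invariant under $e^{t\ad V_i}$. The span of this set contains the $V_i$ and is invariant under the $\ad V_i$, so it equals $\fh$.

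Choose a basis of $\fh$ from this set. By the Poincar\'e--Birkhoff--Witt theorem, the module is finite dimensional. By Lie's theorem, $\fh$ acts on its complexification by triangular matrices. The diagonal entries are characters of $\fh$ that vanish on the generators, so they are zero. Take $N'$ to be the dimension of the module.
\end{proof}

Let $C_0^\infty(X)$ be the space of smooth functions of mean zero. Let $\cZ$ be the algebra of operators $P$ on this space that commute with all left translations and have finite order. The latter means that $\|Pw\|_t\leq C_{P,t}\|w\|_{t+s}$ for some $s$ and all $t$. Elements of $\cZ$ commute with $\cU(\fg)$.

\begin{Pro}\label{unity}
For every line $\ell$ and every $N\geq1$ there are finitely many $P_\nu\in\cZ$, $q_\nu\in\cU(\fg)$ and indices $i_\nu$ with $\chi_{i_\nu}\notin\ell$, such that
\begin{equation}\label{id1}
1=\sum_\nu P_\nu\,q_\nu\,W_{i_\nu}^N\qquad\text{on }C_0^\infty(X).
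\end{equation}
\end{Pro}
\begin{proof}
Let $\pi_j$ be the orthogonal projection onto the functions that are invariant under $\mathsf C_{j+1}$ and have mean zero on the orbits of $\mathsf C_j$. Then $\pi_j\in\cZ$ and $\sum\pi_j=1$. On the range of $\pi_j$, the group $\mathsf C_j$ acts through a torus with Lie algebra $\fc_j/\fc_{j+1}$, and this action commutes with $\sG$. The range therefore splits into components indexed by the nonzero characters $\omega$ of that torus. The components are orthogonal in every Sobolev norm, and $|\omega|\,\|w\|_t\leq C_t\|w\|_{t+1}$ on the component of $\omega$.

Choose a basis $(Z_l)$ of $\fh_\ell\cap\fc_j$ with algebraic coordinates, and put $\Box_j=-\sum Z_l^2$. It acts on the component of $\omega$ as the scalar $4\pi^2\sum\omega(Z_l)^2$. By Lemma \ref{irr} this scalar is nonzero. By Liouville's inequality it is at least $C^{-1}|\omega|^{-C}$. Hence $\Box_j^{-1}\pi_j\in\cZ$.

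Lemma \ref{ideal}, applied to $\fh_\ell$, gives $\Box_j^{N'}=\sum_{\chi_i\notin\ell}q_{ij}W_i^N$ for some $N'$. Substitute this in the identity $1=\sum_j(\Box_j^{-N'}\pi_j)\,\Box_j^{N'}$.
\end{proof}

Fix an integer $\lambda\geq1$ such that no element of
\[
\Xi=\{\lambda\chi_j+\chi_i:\ \chi_i,\chi_j\text{ linearly independent}\}
\]
is parallel to a nonzero weight. Only finitely many values of $\lambda$ are excluded.

\begin{Cor}\label{unity2}
For every $n\geq1$ there is an identity
\begin{equation}\label{id2}
1=\sum_\nu P'_\nu\,q'_\nu\,p_\nu\qquad\text{on }C_0^\infty(X),
\end{equation}
with finitely many terms, where $P'_\nu\in\cZ$, $q'_\nu\in\cU(\fg)$, and each $p_\nu$ has the form $W_j^{\lambda n}W_i^n$ with $\chi_i,\chi_j$ linearly independent.
\end{Cor}
\begin{proof}
Take \eqref{id1} with exponent $n$. Immediately to the left of each $W_i^n$, insert \eqref{id1} with exponent $\lambda n$ and $\ell=\RR\chi_i$.
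\end{proof}

Conjugation by a left translation fixes $\cZ$. So \eqref{id1} and \eqref{id2} remain true if an element of $\Ad(\sG)$ is applied to all their factors from $\cU(\fg)$.

\subsection{Straightening a family of affine maps}
Translations move the weight spaces. The next lemma finds weight spaces for a finite piece of an orbit.

\begin{Lem}\label{straight}
Let $T\geq2$ and let $\Phi_a\in\Ad(\sG)\rho(a)$ be given for $a\in Q_T$. Suppose that $\Phi_0=1$ and that $\|\Phi_{a+e}\Phi_a^{-1}\|\leq K$ whenever $a,a+e\in Q_T$ and $e\in\cE$. Then there is $g\in\Ad(\sG)$ with
\[
\|\Phi_a\,g\,\rho(a)^{-1}\|\leq T^{C_K}\qquad\text{for all }a\in Q_T.
\]
The element $g$ is given by a polynomial of degree at most $C$ in the entries of the $\Phi_a$ at the vertices of $Q_T$. The coefficients depend only on $\rho$ and $T$, and are at most $e^{CT}$.
\end{Lem}
\begin{proof}
Call a quantity \emph{moderate} if it is at most $T^{C_K}$. Let $\mathsf N_j$ be the lower central series of the unipotent group $\Ad(\sG)$. Put $c_a=\Phi_a\rho(a)^{-1}$ and $\rho_a(g)=\rho(a)g\rho(a)^{-1}$. The increments $c_{a+e}\rho_e(c_a)^{-1}$ are bounded. They do not change when $c_a$ is replaced by $c_a\rho_a(g)$. We show by induction on $j$ that such replacements make all $c_a$ moderate modulo $\mathsf N_j$. For $j=1$ there is nothing to prove.

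Suppose this holds for $j$. Write $c_a=b_ac'_a$, where $c'_a\in\mathsf N_j$ and $\log b_a$ lies in a fixed complement of the Lie algebra of $\mathsf N_j$. Then $b_a$ is moderate, and so is $c'_{a+e}\rho_e(c'_a)^{-1}$. Let $v_a$ be the image of $c'_a$ in the vector space $\mathsf N_j/\mathsf N_{j+1}$. Then $v_{a+e}-\rho_ev_a$ is moderate.

For a weight $\chi$, join $a$ to $a_{-\chi}$ by a path along which $\chi$ does not decrease. Telescoping along it expresses
\[
v_a^\chi-\rho_{a-a_{-\chi}}v^\chi_{a_{-\chi}}
\]
as a sum of at most $2kT$ terms. Each term is the image of a moderate vector of weight $\chi$ under some $\rho_{a-a'}$ with $\chi(a-a')\leq0$. By \eqref{weights}, the sum is moderate. Now lift $-\sum_\chi\rho_{-a_{-\chi}}v^\chi_{a_{-\chi}}$ to $g_j\in\mathsf N_j$, using a fixed linear section of the Lie algebras. Then $c_a\rho_a(g_j)$ is moderate modulo $\mathsf N_{j+1}$.

Take $g=g_1g_2\cdots$. The construction uses a bounded number of group operations, of the polynomial maps $\exp$ and $\log$, of fixed linear maps, and of maps $\rho_a$ with $a\in Q_T$. It uses $\Phi_a$ only at the vertices. This proves the last assertion.
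\end{proof}

\section{The linearized conjugacy equations}\label{s4}

Conjugating $F$ by $\Exp h$ replaces $f_e$ by $f_e+h-G_e^*h$, to first order. So we have to solve $G_e^*h-h=u_e$ approximately. Put
\[
\kappa=\frac1{100(\dim M+4)},\qquad m_0=\frac2\kappa.
\]

\begin{Pro}\label{linear}
For every integer $m\geq m_0$ there is $\gamma_m\in(0,1/m]$ with the following property. For each $\gamma\in(0,\gamma_m]$ there are $r=r(m,\gamma)$ and $\vep_*=\vep_*(m,\gamma)>0$ such that the following holds. Let $F\in\cN$, $0<\vep\leq\vep_*$ and $1\leq R\leq L$ satisfy
\begin{equation}\label{hyp}
\df(F)\leq\vep,\qquad R\leq\vep^{-\gamma_m},\qquad L\leq\vep^{-\kappa},\qquad\max_{e\in\cE}|F_e|_{r;R,L}\leq\vep^{-1}.
\end{equation}
Put $R'=R\vep^{-\gamma}$ and $L'=L\vep^{-1/m}$. Then $\|f_e\|_{C^3}\leq\vep^{0.95}$, and there is a vector field $h=S_{R'}S'_{L'}h$ with
\begin{equation}\label{concl}
\|h\|_{C^0}\leq\vep^{0.9},\qquad\|G_e^*h-h-u_e\|_{C^0}\leq\vep^{1.7}\quad(e\in\cE).
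\end{equation}
\end{Pro}

The proof occupies this section. We follow orbits up to time
\[
T=\Big\lfloor\frac{c_0}m\log\frac1\vep\Big\rfloor.
\]
Here $c_0=c_0(\alpha)>0$ is so small that each of the finitely many factors $e^{CT}$ below is at most $\vep^{-1/(4m)}\leq\vep^{-0.001}$.

The parameters are chosen in the following order. Integers $N,n,s$ and constants $C_m$ depend only on $\alpha$ and $m$. Then we choose $\gamma_m$. Given $\gamma$, we choose an integer $J$, then a large $r$, and finally a small $\vep_*$. We write $T^*$ for a power of $T$ whose exponent depends only on $\alpha,m,\gamma$. It absorbs constants, and it is smaller than any prescribed power of $1/\vep$ once $\vep_*$ is small.

\subsection{Estimates along words}
For a word $w$ in the letters $\cE$, define $G_w$ and $u_w$ by
\[
G_\emptyset=id,\qquad u_\emptyset=0,\qquad G_{ew}=G_e\circ G_w,\qquad u_{ew}=u_w+G_w^*u_e.
\]
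Then $\bar u_w=0$ and $u_{w'w}=u_w+G_w^*u_{w'}$. Write $\Phi_w=\Phi_{G_w}$, and let $\beta_w$ be the map induced by $G_w$ on $Y$.

\begin{Lem}\label{apriori}
Let $w$ and $w'$ be words of length at most $3kT$. Then:
\begin{enumerate}[\rm(a)]
\item $\|f_e\|_{C^3}\leq\vep^{0.95}$ and $\|u_w\|_{C^1}\leq e^{CT}\vep^{0.95}$;
\item $\|u_e(\cdot,y)\|_{C^i(X)}\leq R^i\vep^{-2}$ for $i\leq r$ and $y\in Y$;
\item $\|u_w\|_{C^j}+\|\Phi_w\|_{C^j}\leq\vep^{-1}(L\vep^{-1/(2m)})^j$ for $j<r$;
\item if $w$ and $w'$ have the same sum in $\ZZ^k$, then
\[
\|u_w-u_{w'}\|_{C^0}\leq\vep^{1.8},\qquad\|\Phi_w-\Phi_{w'}\|_{C^0}\leq\vep^{0.9}.
\]
\end{enumerate}
\end{Lem}
\begin{proof}
(a) Regard vector fields as maps into a fixed Euclidean space containing all $E_y$. For $z\in M$, the values $\phi_e(z)$, $G_e(z)$ and $f_e(z)$ are fixed smooth functions of $(z,F_ez)$, $(z,\bar\phi_e(z))$ and $(z,G_e^{-1}F_ez)$, respectively. By \eqref{scale} and Lemma \ref{tame},
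\begin{equation}\label{iso}
\|f_e\|_{C^r}+|G_e^{\pm1}|_{r;1,1}\leq C_rL^r\vep^{-1}.
\end{equation}
Interpolation gives $\|f_e\|_{C^3}\leq C_rL^3\vep^{1-6/r}\leq\vep^{0.95}$. The bound on $u_w$ follows, because the $G_e^{\pm1}$ are bounded in $C^2$.

(b) By (a), both bounds in \eqref{lip} hold. So we can apply Lemma \ref{tame} to the same compositions, with the $(R,L)$ metric on $M$. We obtain in turn $|\phi_e|_r+|\bar\phi_e|_r\leq C_r\vep^{-1}$, then $|G_e^{\pm1}|_{r;R,L}\leq C_rL\vep^{-1}$, and then $|f_e|_r\leq C_rL\vep^{-1}$. In the original metric, a derivative of $f_e$ of order $i$ along $X$ is therefore at most $C_rR^iL\vep^{-1}$.

(c) Interpolate between \eqref{iso} and the $C^0$ bounds on $u_e$ and $(DG_e)^{\pm1}$. This shows that the $C^j$ norms of $u_e$ and $(DG_e)^{\pm1}$ are at most $C_rL_1^j$ for $j<r$, where
\[
L_1=L\vep^{-2/(r-1)}\leq L\vep^{-1/(4m)}.
\]
Now $\Phi_w$ and $G_w^*u_e$ are products of $O(T)$ such factors, each composed with some $G_{w'}$. Every differentiation raises the order of one factor and creates $O(T)$ bounded factors $DG_e$. A derivative of order $j$ is thus a sum of at most $C_rT^j$ terms, each at most $C_re^{C(j+1)T}L_1^j$. This gives (c).

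(d) First let $(v,v')$ be one of the pairs $(e'e,\,ee')$ or $((-e)e,\,\emptyset)$. The corresponding compositions of the maps $F_e$ coincide. Hence $G_{v'}=G_v\circ\Exp z$, where $z$ is independent of $x$ and $\|z\|_{C^1}\leq C\vep^{0.95}$. Define $f_v$ in the same way as $u_v$, with $f_e$ in place of $u_e$. By \eqref{taylor},
\[
f_v=z+f_{v'}+O(\vep^{1.9}).
\]
Subtracting the averages removes $z$ and gives $u_v-u_{v'}=O(\vep^{1.9})$.

Next let $w=w_2vw_1$ and $w'=w_2v'w_1$. Then
\[
u_w-u_{w'}=G_{w_1}^*\big(u_v-u_{v'}+(G_v^*-G_{v'}^*)u_{w_2}\big)=O(e^{CT}\vep^{1.9}),
\]
and $\Phi_w-\Phi_{w'}=O(e^{CT}\vep^{0.95})$. Any two words with the same sum are related by $O(T^2)$ such moves, through words of no greater length.
\end{proof}

For $a\in Q_{T+1}$, fix a shortest word with sum $a$, and denote the associated objects by $G_a,u_a,\Phi_a,\beta_a$. By (d), for $a\in Q_T$ and $e\in\cE$,
\begin{equation}\label{cocycle}
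u_{a+e}=u_a+G_a^*u_e+O(\vep^{1.8})=u_e+G_e^*u_a+O(\vep^{1.8})\qquad\text{in }C^0.
\end{equation}

\subsection{Adapted frames}
By (d), the matrices $\Phi_{a+e}(y)\Phi_a(y)^{-1}$ are uniformly bounded. Lemma \ref{straight}, applied on $Q_{T+1}$, gives $g(y)\in\Ad(\sG)$. Taking $a=0$ in that lemma shows that $\|g(y)^{\pm1}\|\leq T^C$. For $q\in\cU(\fg)$ we write $q^y=g(y)q$.

Call a family $V_1,\dots,V_d\in\fg$ \emph{adapted at} $y$ if
\begin{equation}\label{adapted}
|\Phi_a(y)V_i|\leq T^{C}e^{\chi_i(a)}\qquad\text{for all }a\in Q_T\text{ and all }i.
\end{equation}
We fix this constant $C$ large enough for the following two statements to hold.
\begin{itemize}
\item The family $(W_i^y)$ is adapted at $y$. This follows from Lemma \ref{straight} and \eqref{weights}.
\item The family $(\Phi_e(y)W_i^y)$ is adapted at $\beta_ey$. This follows in the same way, because $\Phi_a(\beta_ey)\Phi_e(y)=\Phi_{a+e}(y)+O(\vep^{0.9})$ and $\vep^{0.9}\leq e^{\chi_i(a)}$.
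\end{itemize}

For $E_y$-valued functions on the fiber over $y$, we write
\[
w\approx w'\qquad\text{if}\qquad\|w-w'\|_{-s}\leq T^*R^s\vep^{1.8}.
\]
The integer $s$ will be increased finitely many times, but it depends only on $\alpha$ and $m$. All estimates are uniform in $y$. The relation $\approx$ is preserved by sums of $T^*$ terms and by $G_e^*$. It is also preserved by elements of $\cZ$ chosen in terms of $m$, and by products of at most $C_m$ vectors of norm at most $T^*$.

By the choice of $\lambda$, there is $\sigma=\sigma(\rho)>0$ with the following property. For large $T$, every $\xi\in\Xi$ and every $i$, some point $a_{\xi,i}\in Q_T$ satisfies
\begin{equation}\label{common}
\xi(a_{\xi,i})\leq-\sigma T,\qquad\text{and}\qquad\chi_i(a_{\xi,i})\leq-\sigma T\quad\text{if }\chi_i\ne0.
\end{equation}

Let $p=Z_1\cdots Z_l$ with $Z_j\in\fg$ and $l\leq r$. By \eqref{chain} and Lemma \ref{apriori}(b), on the fiber over $y$ we have
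\begin{equation}\label{basic}
\|p\,G_a^*u_e\|_0\leq C_r\,e^{CT}R^l\vep^{-2}\prod_{j=1}^l|\Phi_a(y)Z_j|.
\end{equation}

\begin{Lem}\label{transport}
Let $p=Z_1\cdots Z_l$, with $l\leq C_m$ and $|Z_j|\leq T^*$, and let $\chi$ be a linear form. Suppose that $\prod_j|\Phi_a(y)Z_j|\leq T^*\vep^5$ for all $a\in Q_T$ with $\chi(a)\leq-\sigma T$. Then for every such $a$ and every $e\in\cE$,
\[
pu_a\approx pu_{a_\chi}\approx pu_{a_\chi+e}\qquad\text{on the fiber over }y.
\]
\end{Lem}
\begin{proof}
Join $a$ to $a_\chi$ by a path along which $\chi$ does not increase, and add the last step $e$. By \eqref{cocycle}, each step changes $pu_{a'}$ by a term $p\,G_{a'}^*u_{e'}$ plus the image under $p$ of an error $O(\vep^{1.8})$. The first term is $\approx0$ by \eqref{basic}. The second is $\approx0$ as soon as $s\geq l$.
\end{proof}

\subsection{Construction of the solution}
Put $N=\lceil10m/(c_0\sigma)\rceil$, so that $e^{-N\sigma T}\leq\vep^5$. Take an identity \eqref{id1} with this exponent, for any line $\ell$. Abbreviate $W_\nu=W_{i_\nu}$ and $a_\nu=a_{\chi_{i_\nu}}$. Define
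\begin{equation}\label{formula}
\sh(\cdot,y)=-\sum_\nu P_\nu\,q_\nu^y\,(W_\nu^y)^N\,u_{a_\nu}(\cdot,y).
\end{equation}
This vector field has mean zero on each fiber.

Let $s_1$ bound the degrees of the $q_\nu W_\nu^N$. Choose $n\geq N+Cs_1/\sigma$, where $C$ is such that $|\chi_i(a)|\leq CT$ on $Q_T$ for all $i$. A \emph{test operator at} $y$ is an operator
\[
p=V_j^{\lambda n}V_i^n,
\]
where $(V_1,\dots,V_d)$ is adapted at $y$ and $\chi_i,\chi_j$ are linearly independent. Its \emph{type} is $\xi=\lambda\chi_j+\chi_i\in\Xi$. Lemma \ref{transport} applies to $p$, with $\chi=\xi$. By the choice of $n$, it also applies to $p$ times any monomial of degree at most $s_1$ in the $W_i^y$.

Fix an identity \eqref{id2} with this $n$. The operators $p_\nu^y$ are test operators at $y$. Consequently, for $w$ of mean zero,
\begin{equation}\label{test}
p_\nu^yw\approx0\ \text{ for all }\nu\quad\Longrightarrow\quad w\approx0.
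\end{equation}

\begin{Lem}\label{char}
If $p$ is a test operator at $y$ of type $\xi$, then $p\,\sh\approx-p\,u_{a_\xi}$ on the fiber over $y$.
\end{Lem}
\begin{proof}
Fix $\nu$ and let $a=a_{\xi,i_\nu}$ be as in \eqref{common}. Lemma \ref{transport}, with $\chi=\chi_{i_\nu}$, gives
\[
(W_\nu^y)^Nu_{a_\nu}\approx(W_\nu^y)^Nu_a.
\]
Apply $pq_\nu^y$ to both sides. Then use Lemma \ref{transport} again, with $\chi=\xi$, to pass from $a$ to $a_\xi$:
\[
p\,q_\nu^y(W_\nu^y)^Nu_{a_\nu}\approx p\,q_\nu^y(W_\nu^y)^Nu_a\approx p\,q_\nu^y(W_\nu^y)^Nu_{a_\xi}.
\]
Now apply $P_\nu$, which commutes with $p$, and sum over $\nu$. By \eqref{id1} conjugated by $g(y)$, the right side becomes $pu_{a_\xi}$.
\end{proof}

\begin{Lem}\label{solve}
We have $G_e^*\sh-\sh\approx u_e$ on every fiber.
\end{Lem}
\begin{proof}
Let $p=p_\nu^y$ have type $\xi$, and put $a=a_\xi$. Then $p'=\Phi_e(y)p$ is a test operator at $\beta_ey$ of the same type. By \eqref{chain}, Lemma \ref{char} at $\beta_ey$, and \eqref{cocycle},
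\[
p\,G_e^*\sh=G_e^*(p'\sh)\approx-G_e^*(p'u_a)=-p\,G_e^*u_a\approx-pu_{a+e}+pu_e.
\]
By Lemma \ref{transport} and Lemma \ref{char} at $y$, we have $-pu_{a+e}\approx-pu_a\approx p\sh$. Hence $p(G_e^*\sh-\sh-u_e)\approx0$. Now use \eqref{test}.
\end{proof}

\subsection{Regularity of the solution}
We first show that $\sh$ has essentially no frequencies above $R'$ along $X$.

\begin{Lem}\label{vertical}
We have $S_{R'}\sh\approx\sh$ on every fiber.
\end{Lem}
\begin{proof}
Let $p=p_\nu^y$ have type $\xi$, and fix $i$. Join $0$ to $a_{\xi,i}$ by a shortest path, taking first the steps on which $\chi_i$ decreases. Then $\chi_i\leq0$ along the path. Let
\[
v_i=-\sum p\,G_a^*u_e,
\]
where the sum runs over the steps $a\to a+e$ of this path. By Lemma \ref{char}, Lemma \ref{transport} and \eqref{cocycle},
\[
p\sh\approx-pu_{a_\xi}\approx-pu_{a_{\xi,i}}\approx v_i.
\]
Along the path we have $|\Phi_a(y)W_i^y|\leq T^C$. So for any integer $J$, with $r\geq2J+\deg p$, the estimate \eqref{basic} gives
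\begin{equation}\label{pure}
\|(W_i^y)^{2J}v_i\|_0\leq T^*\vep^{-C_m}R^{2J}.
\end{equation}
The constant $C_m$ does not depend on $J$.

The operator $D=\sum_iW_i^{2J}$ is elliptic and self-adjoint, and its kernel consists of the constants. So it is invertible on functions of mean zero, and its inverse has order $-2J$. The operator $D^y$ is conjugate to $D$ by a left translation whose derivative and inverse derivative have norm at most $T^C$. The Sobolev bounds for $(D^y)^{-1}$ are therefore those for $D^{-1}$, up to factors $T^*$. Write
\[
p\sh=(D^y)^{-1}\sum_i(W_i^y)^{2J}v_i+\sum_i(D^y)^{-1}(W_i^y)^{2J}(p\sh-v_i).
\]
The first term has $\|\cdot\|_{2J}$ norm at most $T^*\vep^{-C_m}R^{2J}$, by \eqref{pure}. The operators in the second sum have order zero. So that sum is $\approx0$, with a value of $s$ that does not depend on $J$.

Insert these decompositions in \eqref{id2}, conjugated by $g(y)$. We obtain $\sh=v+v'$, where $v'\approx0$ and $\|v\|_{2J-s}\leq T^*\vep^{-C_m}R^{2J}$. By \eqref{smooth},
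\[
\|(1-S_{R'})v\|_{-s}\leq T^*\vep^{2J\gamma-C_m}.
\]
Choose $J$ with $2J\gamma\geq C_m+2$. Since $1-S_{R'}$ has norm at most one in every Sobolev space, $(1-S_{R'})\sh\approx0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
The integer $s$ has now reached its final value, which we take larger than the orders of the operators in \eqref{formula}. Choose $\gamma_m\leq1/m$ with $2\gamma_m(2s+d)\leq0.01$. Then $R'^{\,2s+d}\leq\vep^{-0.01}$. Put
\[
h_1=S_{R'}\sh,\qquad h=S'_{L'}h_1.
\]
By \eqref{formula}, \eqref{smooth} and Lemma \ref{apriori}(a),
\[
\|h_1\|_{C^0}\leq T^*R'^{\,s+d}e^{CT}\vep^{0.95}\leq\vep^{0.92}.
\]

Next we estimate the derivatives of $h_1$ along $Y$. Expand $q_\nu^y(W_\nu^y)^N$ in fixed monomials $q\in\cU(\fg)$. By Lemma \ref{straight}, the coefficients are polynomials of degree at most $C_m$ in the entries of the $\Phi_a(y)$, and the coefficients of these polynomials are at most $\vep^{-C_m}$. The operators $S_{R'}P_\nu q$ do not depend on $y$, and have norm at most $T^*R'^{\,s+d}$ on $C^0(X)$. So Lemma \ref{apriori}(c) and the Leibniz rule give
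\[
\sup_x\|h_1(x,\cdot)\|_{C^{r-1}(Y)}\leq\vep^{-C_m}\big(L\vep^{-1/(2m)}\big)^{r-1},
\]
with $C_m$ independent of $r$. By \eqref{smooth},
\[
\|h-h_1\|_{C^0}\leq C_rL'^{\,\dim Y}\vep^{(r-1)/(2m)-C_m}\leq\vep^2
\]
if $r$ is large. Hence $\|h\|_{C^0}\leq\vep^{0.9}$. By Lemma \ref{vertical} we also have $h\approx\sh$.

Let $w=G_e^*h-h-u_e$. Then $w\approx0$ by Lemma \ref{solve}. Put $i=100(d+s)-s$, and assume $r\geq i$. Since $h=S_{R'}h$, Lemma \ref{apriori}(b) gives $\|w\|_i\leq T^*R'^{\,i}\vep^{-2}$ on every fiber. The Sobolev embedding theorem and interpolation now yield
\[
\|w\|_{C^0(X)}\leq C\|w\|_d\leq C\|w\|_{-s}^{0.99}\|w\|_i^{0.01}\leq T^*R'^{\,2s+d}\vep^{1.762}\leq\vep^{1.7}.\qedhere
\]
\end{proof}

\section{The KAM scheme and proof of Theorem \ref{A}}\label{s5}

\subsection{The inductive step}

\begin{Pro}\label{step}
In the situation of Proposition \ref{linear}, let $H$ be the time-one map of $h$, and let $F'=H^{-1}\circ F\circ H$. Then $\|h\|_{C^4}\leq\vep^{0.85}$, and for all $n\geq1$,
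\begin{equation}\label{growth}
\|h\|_{C^n}\leq C_nL'^{\,n+\dim M}\vep^{0.9},\qquad|F'_e|_{n;R',L'}\leq C_n\frac{L'}L\,|F_e|_{n;R,L}.
\end{equation}
The constants $C_n$ depend only on $n$ and $\alpha$. If $F'\in\cN$, then $\df(F')\leq\vep^{3/2}$.
\end{Pro}
\begin{proof}
We have $R'\leq L'\leq\vep^{-2\kappa}$. The bounds on $h$ follow from \eqref{band}. The same inequality shows that, in the $(R',L')$ metric, the $C^n$ norm of $h$ is at most $C_nL'^{\,1+\dim M}\vep^{0.9}\leq C_n$. These metrics have uniformly bounded geometry, so $|H^{\pm1}|_{n;R',L'}\leq C_n$.

Since $\|f_e\|_{C^1}\leq1/L'$, we have $|F_e|_{1;R',L'}\leq C$ by \eqref{lip}. Lemma \ref{tame} and \eqref{scale} give the second estimate in \eqref{growth}.

By \eqref{taylor} and \eqref{concl}, up to errors $O(\vep^{1.7})$ in $C^0$,
\[
F'_e=G_e\circ\Exp(f_e+h-G_e^*h)=G_e\circ\Exp\bar f_e.
\]
The last map has the form $\alpha(e)\circ\Exp z_e$ with $z_e$ independent of $x$. Hence $\df(F')\leq C\vep^{1.7}\leq\vep^{3/2}$.
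\end{proof}

\subsection{Proof of Theorem \ref{A}}
We may assume that the sequence $\gamma_m$ is decreasing. By a \emph{step at level} $m$ we mean an application of Proposition \ref{step} with the parameters $m$ and $\gamma=\gamma_{m+1}/4$. Let $r_m$ and $\vep_{*,m}$ be the corresponding constants, and set $\mu=\max(r_{m_0},4)$.

Fix a small $\vep_0$ and put $\vep_j=\vep_0^{(3/2)^j}$. Let $\widetilde\alpha$ be so close to $\alpha$ in $C^\mu$ that $\df(\widetilde\alpha)\leq\vep_0$. Start with $F^{(0)}=\widetilde\alpha$ and $R_0=L_0=1$, at level $m_0$. At time $j$, a step at the current level $m_j$ produces
\[
F^{(j+1)}=H_j^{-1}\circ F^{(j)}\circ H_j,\qquad R_{j+1}=R_j\vep_j^{-\gamma_{m_j+1}/4},\qquad L_{j+1}=L_j\vep_j^{-1/m_j}.
\]
The levels will be nondecreasing. We check that the hypotheses persist, and that the level can be raised infinitely often.

\emph{The neighborhood and the defect.} Since $\|h_j\|_{C^4}\leq\vep_j^{0.85}$, the maps $U_j=H_0\circ\cdots\circ H_{j-1}$ stay within $C\vep_0^{0.85}$ of the identity in $C^3$. So $F^{(j)}=U_j^{-1}\circ\widetilde\alpha\circ U_j$ stays in $\cN$, and $\df(F^{(j)})\leq\vep_j$.

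\emph{The scales.} Write $R_j=\vep_j^{-x_j}$ and $L_j=\vep_j^{-y_j}$. Then $x_0=y_0=0$ and
\begin{equation}\label{rec}
x_{j+1}=\tfrac23\big(x_j+\tfrac14\gamma_{m_j+1}\big),\qquad y_{j+1}=\tfrac23\big(y_j+\tfrac1{m_j}\big).
\end{equation}
Hence $x_j\leq y_j\leq\kappa$ for all $j$. While the level equals $m$, the inequality $x_j\leq\gamma_m$ is preserved. If we stayed at that level forever, $x_j$ would tend to $\gamma_{m+1}/2$.

\emph{The high norms.} By \eqref{growth}, for every $n$,
\[
\max_e|F_e^{(j)}|_{n;R_j,L_j}\leq C_n^j\,L_j\max_e|\widetilde\alpha(e)|_{n;1,1}.
\]
The constants $C_n$ do not depend on the levels, $L_j\leq\vep_j^{-1/2}$, and $\vep_j$ decays superexponentially. So for each $m$ there is a time $j_m$, independent of the choice of levels, with the following property. For $j\geq j_m$ we have $\vep_j\leq\vep_{*,m}$, and the last condition in \eqref{hyp} holds with $r=r_m$. The time $j_m$ may depend on $\widetilde\alpha$. However, $j_{m_0}=0$ if $\vep_0$ is small, because $\widetilde\alpha$ is bounded in $C^\mu$.

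We raise the level from $m$ to $m+1$ at the first subsequent time $j\geq j_{m+1}$ at which $x_j\leq\gamma_{m+1}$. Such a time exists by what we have just shown. Thus \eqref{hyp} holds at every step, and $m_j\to\infty$.

By \eqref{rec}, $y_j\to0$. For each fixed $n$, the estimate \eqref{growth} then gives $\|h_j\|_{C^n}\leq\vep_j^{1/2}$ for all large $j$. Therefore $U_j$ converges in $C^\infty$ to a diffeomorphism $U$, which lies within $C\vep_0^{0.85}$ of the identity in $C^3$. The action $U^{-1}\circ\widetilde\alpha\circ U$ has defect zero. Its generators are thus of the form $\alpha(e)\circ\Exp z_e$, with $z_e$ small and independent of $x$. So it is skew-affine with linear part $\rho$. \qed

\section{Proofs of Theorems \ref{B}, \ref{C} and \ref{D}}\label{s6}

\subsection{Proof of Theorem \ref{B}}
Let $v$ be a common eigenvector, with $\rho(a)v=e^{\chi(a)}v$. Then $\chi\ne0$, because $\rho$ is higher rank. Fix a large integer $n$. Let $\omega$ and $\psi$ be smooth functions on $\TT^1$ that equal $y$ and $y^n$ near $0$. The vector field
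\[
(\xi+\eta\psi(y))\,\partial_\xi+\tfrac1n\,\omega(y)\,\partial_y
\]
on $\RR\times\TT^1$ has a flow of the form $(\xi,y)\mapsto(e^t\xi+\eta b_t(y),\varphi_t(y))$. For each $t$ and for $y$ near $0$, we have $\varphi_t(y)=e^{t/n}y$ and $b_t(y)=te^ty^n$. The formula
\[
\widetilde\alpha(a)(x,y)=\big(\rho(a)x+\eta\,b_{\chi(a)}(y)\,v,\ \varphi_{\chi(a)}(y)\big)
\]
defines a smooth action. Keep $\omega$ fixed, and let $n\to\infty$ while $\eta\ne0$ tends to zero fast enough. Then $\widetilde\alpha\to\rho\times id$ in $C^\infty$.

Suppose that $\widetilde\alpha$ is smoothly conjugate to some $\rho\times\beta'$. The fixed point $(0,0)$ corresponds to a fixed point $(x_0,y_0)$ of the product. The circle $\{x_0\}\times\TT^1$ then gives a smooth invariant curve through $(0,0)$. The derivative of $\widetilde\alpha(a)$ at $(0,0)$ is $\rho(a)\oplus e^{\chi(a)/n}$. Comparing determinants shows that the multiplier along the curve is $e^{\chi(a)/n}$.

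For large $n$, the form $\chi/n$ is not a weight of $\rho$. So the curve is tangent to the $y$-axis, and it is locally a graph over this axis. Let $\zeta(y)$ be the $v$-component of the graph in an eigenbasis. For $t=\chi(a)\ne0$, invariance gives
\[
\zeta(e^{t/n}y)=e^t\zeta(y)+\eta\,te^ty^n.
\]
Comparing the Taylor coefficients of $y^n$ yields $\eta te^t=0$, a contradiction. \qed

\subsection{Removing the translation part}

\begin{Lem}\label{remove}
Let $\widehat\alpha(a)(x,y)=(c(a,y)\rho(a)x,\beta(a)y)$ be a skew-affine action, with $c(e,\cdot)$ close to the identity for $e\in\cE$. Assume one of the following:
\begin{enumerate}[\rm(i)]
\item $\beta$ is trivial on a subgroup $\Gamma$, and $\rho(\Gamma)$ fixes no nonzero vector of $\fg$;
\item $\beta$ is isometric, and $\rho$ contains an Anosov element.
\end{enumerate}
Then $\widehat\alpha$ is $C^\infty$-conjugate to $\rho\times\beta$.
\end{Lem}
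\begin{proof}
By smallness, the $c(e,\cdot)$ lift to $\sG$ and the lifted generators still commute. So we may assume that $c$ takes values in $\sG$ and satisfies
\[
c(a+a',y)=c(a,\beta(a')y)\,\rho(a)(c(a',y)).
\]
Conjugation by $(x,y)\mapsto(\psi(y)x,y)$ replaces $c(a,y)$ by $\psi(\beta(a)y)^{-1}c(a,y)\rho(a)(\psi(y))$. We show that if $c$ takes values in $\mathsf C_j$, such a conjugation makes it take values in $\mathsf C_{j+1}$. The lemma then follows by induction.

Let $\ZZ^k$ act on $C^\infty(Y,\fc_j/\fc_{j+1})$ by $a\cdot\psi=\rho(a)^{-1}\psi\circ\beta(a)$. Let $v(a)$ be the image of $\rho(a)^{-1}c(a,\cdot)$ in this space. Then
\[
(a-1)\cdot v(a')=(a'-1)\cdot v(a),
\]
and we need $\psi$ with $(a-1)\cdot\psi=v(a)$ for all $a$. Suppose that a finite real combination $z=\sum z_{a'}(a'-1)$ acts invertibly. Then $\psi=z^{-1}\sum z_{a'}v(a')$ is a solution.

In case (i), no joint eigenvalue of $\rho$ is trivial on $\Gamma$. So a generic combination over generators of $\Gamma$ acts as an invertible constant matrix. In case (ii), take $z=a'-1$ with $\rho(a')$ Anosov. Since $\beta(a')$ is an isometry, $z$ is inverted by Neumann series on the stable and unstable subspaces. These series converge in every $C^n$.
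\end{proof}

\subsection{Proof of Theorem \ref{C}}
If $X$ is a torus, a nonzero vector fixed by $\rho(\Gamma)$ would give a quotient torus on which $\rho$ acts through a finite group. So the assumption on $\Gamma$ is automatic in that case.

Let $U$ be given by Theorem \ref{A}, and let $\widehat\beta$ be the new factor action. Each $\Sigma_y=U(X\times\{y\})$ is the graph of a map that is $C^1$-close to a constant. These graphs are pairwise disjoint, and $\widetilde\alpha(n_i)\Sigma_y=\Sigma_{\widehat\beta(n_i)y}$. The intersection property therefore forces $\widehat\beta(n_i)=id$.

Thus $\widehat\beta$ and $\beta$ are $C^1$-close smooth actions of the finite group $\ZZ^k/\Gamma$. Sufficiently $C^1$-close smooth actions of a compact group on a closed manifold are smoothly conjugate \cite{Pal,GK}. So we may assume that $\widehat\beta=\beta$. Lemma \ref{remove}(i) finishes the proof. \qed

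\subsection{Proof of Theorem \ref{D}}
By Theorem \ref{A}, we may assume that the perturbed action is skew-affine, with small translation part. Its invariant volume projects to a smooth positive density on $\TT^1$ that is invariant under the factor action. Use the normalized integral of this density as the coordinate on $\TT^1$. The factor action preserves orientation, so it becomes an action $\beta'$ by rotations. The last assertion is Lemma \ref{remove}(ii). \qed

\end{document}
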